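# The sharp lifespan of 2D shallow water waves scattered by an arbitrary array of partially immersed obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small irrotational solutions of the nonlinear shallow water equations in horizontal dimension two, around finitely many fixed bodies with vertical walls. Each body is either partially immersed, which leads to the nonlocal boundary condition of Iguchi and Lannes, or stands on the bottom. Nothing is assumed on the shapes or positions of the bodies, so they may trap waves stably. For waves of size $\varepsilon$ generated outside a sufficiently large disc, we prove that the lifespan satisfies $\varepsilon^2T_\varepsilon\to\tau_*^2$. Here $\tau_*\in(0,\infty)$ is the breaking time of a Burgers equation whose initial datum is given by the radiation field of the linear scattered wave. The lower bound uses no decay rate for the local energy. It rests on a trace class argument, which shows that an incident wave has time integrable local energy in every geometry, and on an averaged dispersive estimate. The upper bound holds for all nonzero data, with no nondegeneracy condition, and follows from a Hopf–Lax inequality satisfied asymptotically by classical solutions.

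## 1. Introduction

### 1.1. General setting

Wave energy devices and offshore platforms are installed in groups. One reason for coupling a shallow water model with floating structures [La] is to follow nonlinear waves through such a group over long distances and times. Iguchi and Lannes [IL2] proved that the two-dimensional model is locally well-posed. It remains to know how long a small wave survives, and whether it breaks. The answer could depend strongly on the layout, because several bodies, or one body with a cavity, can retain waves for a very long time.

We use units in which gravity and the depth at rest equal $1$. The horizontal sections of the bodies are smooth, bounded, simply connected domains $\mathcal I_1,\dots,\mathcal I_J\subset\mathbb R^2$ with disjoint closures. Let $\mathcal E$ be the complement of these closures, $\Gamma=\partial\mathcal E$, and $N$ the unit normal pointing into $\mathcal E$. The unknowns are the surface elevation $\zeta$ and the velocity potential $\phi$. With $h=1+\zeta$ and $v=\nabla\phi$, they solve

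$$
\begin{cases}
\partial_t\zeta+\nabla\cdot(hv)=0,\qquad \partial_t\phi+\zeta+\frac12|v|^2=0&\text{in }\mathcal E,\\
N\cdot(hv)=\Lambda\phi&\text{on }\Gamma .
\end{cases}\tag{1.1}
$$

The operator $\Lambda$ acts separately on each $\partial\mathcal I_j$, in one of two ways.

- If the body is partially immersed, the depth under it is a positive function $h_{\rm i}\in C^\infty(\overline{\mathcal I_j})$. Then $\Lambda\phi=h_{\rm i}N\cdot\nabla\phi_{\rm i}$, where $\nabla\cdot(h_{\rm i}\nabla\phi_{\rm i})=0$ in $\mathcal I_j$ and $\phi_{\rm i}=\phi$ on $\partial\mathcal I_j$. This is the model of [IL2].
- If the body stands on the bottom, then $\Lambda=0$.

We call these data a *configuration*. When $\Lambda=0$ on all of $\Gamma$, (1.1) is the irrotational isentropic Euler system with adiabatic exponent $2$ and the slip condition.

### 1.2. Main result

Let $P$ be the self-adjoint realization of $-\Delta$ in $L^2(\mathcal E)$ with the boundary condition $\partial_Nf=\Lambda f$. We fix an integer $m\ge5$.

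**Assumption 1.** The pair $(\zeta_0,\phi_0)\ne0$ belongs to the domain of every power of $P$. The initial data $(\zeta^\varepsilon,\phi^\varepsilon)$ satisfy the compatibility conditions for (1.1) up to order $m-1$, and
$$\|\zeta^\varepsilon-\varepsilon\zeta_0\|_{H^m}+\|\phi^\varepsilon-\varepsilon\phi_0\|_{H^{m+1}}=O(\varepsilon^2).$$
All these functions are supported in a fixed disc $\{|x|\le R_1\}$.

For instance, one can take $(\zeta^\varepsilon,\phi^\varepsilon)=\varepsilon(\zeta_0,\phi_0)$ with $\zeta_0,\phi_0\in C_c^\infty(\mathcal E)$.

Put $u=(\zeta,v)$ and $\mathbb W^m_T=\bigcap_{j\le m}C^j([0,T];H^{m-j}(\mathcal E))$. Let $T_\varepsilon$ be the maximal existence time of the subcritical ($h>|v|^2$) solution $u\in\mathbb W^m_T$. Let $T^1_\varepsilon\ge T_\varepsilon$ be the supremum of the $T$ for which there is a solution with $u\in C^1_{\rm b}([0,T]\times\overline{\mathcal E})$ and $h>0$.

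Write $x=r\omega$, $\omega=(\cos\theta,\sin\theta)$, and $q=r-t$. The linear scattered wave $\phi_L$ solves
$$\partial_t^2\phi_L+P\phi_L=0,\qquad(\phi_L,-\partial_t\phi_L)|_{t=0}=(\phi_0,\zeta_0).$$
Its Friedlander radiation field is $F(q,\theta)=\lim_{r\to\infty}r^{1/2}\phi_L(r-q,r\omega)$. We set
$$V_0=\partial_qF,\qquad\tau_*=\sup\{\tau\ge0:\ 1+3\tau\,\partial_qV_0>0\ \text{on }\mathbb R\times\mathbb T\}.$$
Thus $\tau_*$ is the breaking time for
$$\partial_\tau V+3V\partial_qV=0,\qquad V|_{\tau=0}=V_0.\tag{1.2}$$

**Theorem 1.** *For every configuration there is a radius $R_*$ such that the following holds under Assumption 1.*

(i) *We have $\tau_*<\infty$ and $\limsup_{\varepsilon\to0}\varepsilon^2T^1_\varepsilon\le\tau_*^2$.*

(ii) *If $\zeta_0$ and $\phi_0$ vanish for $|x|<R_*$, then $\tau_*>0$ and*
$$\lim_{\varepsilon\to0}\varepsilon^2T_\varepsilon=\lim_{\varepsilon\to0}\varepsilon^2T^1_\varepsilon=\tau_*^2 .$$

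(iii) *In case (ii), let $0<\tau<\tau_*$ and $t=\tau^2/\varepsilon^2$. Then $\varepsilon^{-2}\zeta(t,(t+q)\omega)$ converges to $\tau^{-1}V(\tau,q,\theta)$ in $C^1_{\rm loc}(\mathbb R\times\mathbb T)$. The limiting front steepens according to $\min\partial_qV=-1/(3(\tau_*-\tau))$.*

**Remark 1.** The support condition in (ii) concerns only the leading part of the data. It is used only to prove
$$\partial_{t,x}^\alpha\phi_L\in L^2\big((0,\infty)\times(\mathcal E\cap\{|x|<R\})\big)\quad\text{for all }\alpha\text{ and }R,\tag{D}$$
and (ii), (iii) hold for all data satisfying (D). We do not prove the lower bound for waves created inside a trap, and we do not describe the singularity at time $T_\varepsilon$ itself.

### 1.3. Related results

Models of this type were solved locally in time in one dimension in [IL1], under radial symmetry in [Bo], and in two dimensions in [IL2]. A priori estimates for non-vertical walls are in [IL3]. We know of no result on the large time behavior of the two-dimensional model.

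Without obstacles, the lower bound for the lifespan in terms of the radiation field is due to John and Hörmander; see [Hö, §6.5]. Alinhac [Al] proved that it is sharp under a nondegeneracy condition on the data. Geometric descriptions of shock formation go back to Christodoulou [Ch], and the recent work [KWYY] shows that shocks are inevitable for small three-dimensional Euler flows. The moment method of Sideris [Si], carried out in two dimensions by Rammaha [Ra], gives blow-up under sign conditions, without the sharp constant.

In exterior domains, Godin [Go] treated spherically symmetric Euler flows outside a ball. In the plane, Lai, Ren and Xu [LRX] obtained the lower bound $c\,\varepsilon^{-2}|\log\varepsilon|^{-3}$ for the Dirichlet problem outside a star-shaped obstacle. Hou, Yin and Yuan [HYY] obtained $\varepsilon^{-2+\delta}$ for the Neumann problem outside a convex obstacle, including the irrotational Euler equations. The work closest to ours is that of Ding, Hou and Yin [DHY], who study the sharp lifespan for the planar Dirichlet problem by means of its radiation field.

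To our knowledge, all existence results on such time scales rely on local energy decay at a rate which is at least polynomial. This allows some unstable trapping [MS]. In a general geometry, however, only logarithmic decay is available [Bu1]. Theorem 1 needs no geometric hypothesis, and in this respect it appears to be new even when $\Lambda=0$.

The following heuristic explains why such a result is possible. A resonant mode that lives for a time $1/\gamma$ captures a fraction $O(\gamma)$ of the energy of an incident pulse. Its amplitude is $O(\varepsilon\gamma^{1/2})$, so its cumulated nonlinear effect up to time $T$ is $O(\varepsilon T^{1/2})$. This is exactly the size of the corresponding effect for the outgoing wave. Trapping is therefore critical on the time scale $\varepsilon^{-2}$, and the proof cannot afford to lose a logarithm.

Several tools are borrowed. The exterior resolvent estimate adapts those of Burq [Bu2] and Cardoso and Vodev [CV] to the nonlocal boundary condition, through a Carleman estimate in the manner of [LR]. The trace class argument is Rosenblum's lemma from scattering theory. The dispersive estimate is in the spirit of [SS], and the weighted space-time norms are close to those of [KSS]. The approximate solution is a variant of Hörmander's. The upper bound combines Sideris's moments with the Hopf–Lax formula.

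### 1.4. Organization of this article

Section 2 contains notation, the local theory and the radiation field. Section 3 is devoted to linear waves and proves (D). In Section 4 we build an approximate solution whose residual is $O(\varepsilon^2)$ after integration in time. Section 5 proves the lower bound. Section 6 proves the upper bound and completes the proof of Theorem 1.

## 2. Notation and preliminary results

### 2.1. General notation

We write $B_R=\{|x|<R\}$ and $\mathcal E_R=\mathcal E\cap B_R$. We fix $R_0\ge1$ such that $B_{R_0}$ contains the closures of the bodies, and we may assume $R_1\ge R_0$. The norm of $L^p(\mathcal E)$ is $\|\cdot\|_p$, with no index when $p=2$. We put
$$|\!|\!|u|\!|\!|_n=\sum_{j\le n}\|\partial_t^ju\|_{H^{n-j}},\qquad\Box=\partial_t^2-\Delta,\qquad Z=(\partial_t,\partial_r,\partial_\theta).$$
Elements of $\mathbb R\times\mathbb R^2$ are written $(u^{\rm I},u^{\rm II})$.

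The operator $\Lambda$ is symmetric and nonnegative, it annihilates constants, and it is pseudodifferential of order one [Ta]. The form $\|\nabla f\|^2+\langle\Lambda f,f\rangle$ on $H^1(\mathcal E)$ defines $P$ and is equivalent to $\|\nabla f\|^2$. Elliptic regularity for transmission and Neumann problems [Mc, Ch. 4] gives, for $s\in\mathbb N$,
$$\|\nabla f\|_{H^{s+1}}\lesssim\|\Delta f\|_{H^s}+|\partial_Nf-\Lambda f|_{H^{s+1/2}(\Gamma)}+\|\nabla f\|,\tag{2.1}$$
together with the usual localized versions.

### 2.2. Local theory

As in [IL2, §5], we use the quantity
$$W(u)=\big(\zeta+\tfrac12|v|^2,\ hv\big)=u+Q(u,u),$$
where $Q$ is symmetric and bilinear. Its differential is the symmetric matrix
$$\Sigma(u)={\rm Id}+2Q(u,\cdot)=\begin{pmatrix}1&v^{\rm T}\\v&h\,{\rm Id}\end{pmatrix}.$$
With $\mathcal DW=(\nabla\cdot W^{\rm II},\nabla W^{\rm I})$, the interior equations give $\partial_tu+\mathcal DW(u)=0$.

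Compatible data with $u(0)\in H^m$, small in $L^\infty$, generate a unique solution in $\mathbb W^m_T$, where $T$ depends only on a bound for $\|u(0)\|_{H^m}$. This is [IL2, Theorem 5] for one immersed body and [Sc] for a wall. The general case follows by finite speed of propagation in $\mathcal E$, since $\Lambda$ does not couple different bodies.

Finite speed of propagation also shows that every $C^1$ solution vanishes for $q\ge R_1$. Such a solution conserves the energy, so that
$$\int_{\mathcal E}(\zeta^2+h|v|^2)+\langle\Lambda\phi,\phi\rangle\lesssim\varepsilon^2.\tag{2.2}$$

### 2.3. The radiation field

Put $u_L=(-\partial_t\phi_L,\nabla\phi_L)$. By energy conservation for $\partial_t^j\phi_L$ and (2.1), all derivatives of $u_L$ are bounded in $L^2(\mathcal E)$. Moreover, $\phi_L$ grows at most linearly in time and vanishes for $q\ge R_1$.

Fix $\chi\in C_c^\infty(B_{R_1+1})$ equal to $1$ near $\overline{B_{R_1}}$, and let
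$$G=\Box((1-\chi)\phi_L)=[\Delta,\chi]\phi_L.$$
Extended by zero to $t<0$, the function $G$ is smooth. For $r\ge R_2:=2R_1+2$, the retarded potential gives $r^{1/2}\phi_L=\mathcal F(q,1/r,\theta)$, where
$$\mathcal F(q,z,\theta)=\frac1{2\pi}\int_{\mathbb R^2}\int_0^\infty\frac{G(-q-b-\sigma,y)}{\sigma^{1/2}(2+z(\sigma+2b))^{1/2}}\,d\sigma\,dy,\qquad b=|x-y|-r.$$
The function $b$ is smooth in $(z,\theta,y)$ up to $z=0$, and $2z|b|\le1$. Hence $\mathcal F$ is smooth up to $z=0$ and has polynomial growth in $q$, uniformly in $z$. It follows that $F=\mathcal F(\cdot,0,\cdot)$ is smooth and vanishes for $q\ge R_1$, and that
$$u_L=r^{-1/2}V_0(q,\theta)(1,\omega)+O(r^{-3/2})\quad\text{for bounded }q,\tag{2.3}$$
together with all $Z$-derivatives.

**Lemma 1.** *We have $\tau_*<\infty$.*

*Proof.* By (2.3) and the energy bound, $V_0\in L^2(\mathbb R\times\mathbb T)$. If $\tau_*=\infty$, then $V_0$ is nondecreasing in $q$. Hence $V_0=0$ and $F=0$.

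For $s>0$, the function $\tilde\phi=\int_0^\infty e^{-st}\phi_L\,dt$ is in $L^2$ and solves $\Delta\tilde\phi=s^2\tilde\phi$ for $r>R_1$. Its Fourier coefficients in $\theta$ are multiples of the Bessel functions $K_n(sr)\sim(\pi/2sr)^{1/2}e^{-sr}$. By dominated convergence,
$$r^{1/2}e^{sr}\tilde\phi=\int e^{sq}\mathcal F(q,1/r,\theta)\,dq\longrightarrow0,$$
so these coefficients vanish. Thus $\phi_L=0$ for $r>R_1$ and all $t>0$. Since $\mathcal E$ is connected, Holmgren's theorem gives $\phi_L=0$ in $\mathcal E$ for large $t$. Energy conservation then contradicts $(\zeta_0,\phi_0)\neq0$. ∎

## 3. Linear waves outside an arbitrary configuration

In Sections 3.1 and 3.2 we study bounded frequencies and deduce a dispersive estimate. High frequencies are treated in Sections 3.3 and 3.4, and (D) is proved in Section 3.5.

For $\operatorname{Im}k>0$, let $\mathcal R(k)=(P-k^2)^{-1}$. Let $\mathcal R_0(k)$ be the convolution with $\frac i4H_0(k|x|)$, where $H_n$ is the Hankel function of the first kind.

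### 3.1. The resolvent at bounded frequencies

**Lemma 2.** *For $R\ge R_0+1$, the operator $\mathcal R(k):L^2(\mathcal E_R)\to H^1(\mathcal E_R)$ extends continuously to $\{\operatorname{Im}k\ge0\}\setminus\{0\}$. Its norm is $O(|\log|k||)$ as $k\to0$.*

*Proof.* We use a standard gluing argument; compare [Va]. Let $\chi_0,\chi_1\in C_c^\infty(B_R)$, with $\chi_0=1$ on $B_{R_0}$ and $\chi_1=1$ on $\operatorname{supp}\chi_0$. For $k_0\in\mathbb R$ and $f\in L^2(\mathcal E_R)$, consider
$$(-\Delta-k_0^2)U=f,\qquad\partial_NU=\Lambda U.$$

If $k_0\ne0$, there is a unique outgoing solution. Indeed, the usual reduction to a disc is Fredholm of index zero because $\Lambda\ge0$. Uniqueness follows from the symmetry of $\Lambda$, Rellich's lemma and unique continuation.

If $k_0=0$, there is a solution with $U+\frac1{2\pi}(\int f)\log r\to0$ at infinity. Subtracting a multiple of $(1-\chi_0)\log r$ reduces this to the case $\int f=0$, which is solved by the Lax–Milgram lemma modulo constants.

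In both cases $(1-\chi_1)U=\mathcal R_0(k_0)g$ with $g=(1-\chi_1)f+[\Delta,\chi_1]U$, where $\mathcal R_0(0)$ is the convolution with $-\frac1{2\pi}\log|x|$. Put
$$d=\mathcal R_0(k)g-\mathcal R_0(k_0)g-c.$$
Here $c=0$ if $k_0\neq0$. If $k_0=0$, then $c=O(|\log|k||)\int g$ is the constant coming from the expansion of $H_0$ at the origin. Then $d\to0$ in $H^1(B_R)$ as $k\to k_0$, uniformly for $\|f\|\le1$.

The function $U_k=U+c+(1-\chi_0)d$ satisfies the boundary condition and equals $\mathcal R_0(k)g$ for $r\ge R$. Moreover,
$$(-\Delta-k^2)U_k=f+(k_0^2-k^2)(\chi_1U+\chi_0c)+[\Delta,\chi_0]d.$$
The right-hand side is $f$ plus an operator on $L^2(\mathcal E_R)$, applied to $f$, whose norm tends to $0$ as $k\to k_0$. A Neumann series concludes the proof. ∎

Zero is not an eigenvalue of $P$. By Stone's formula, the spectral measure of $\sqrt P$ associated with a compactly supported $f$ therefore has the density
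$$\mu_f(k)=\frac{2k}\pi\operatorname{Im}(\mathcal R(k)f,f).\tag{3.1}$$

### 3.2. An averaged dispersive estimate

The next estimate only improves the trivial bound by a factor that tends to zero, but it holds in every configuration. We write $H^{-1}$ for the dual of $H^1(\mathcal E)$.

**Proposition 1.** *There is a function $\gamma(T)\to0$ as $T\to\infty$ with the following property. If $T'\le T$ and $\psi\in C([0,T'];H^1)\cap C^1([0,T'];L^2)$ solves $\partial_t^2\psi+P\psi=f$, then*
$$\int_0^{T'}\|\psi\|_8\,dt\le T\gamma(T)\Big(\sup_t\|\psi\|_{H^1}+\|\partial_t\psi(0)\|+\|f\|_{L^1(0,T';H^{-1})}\Big).$$

*Proof.* Fix $K\ge2$. Let $\Pi_-,\Pi,\Pi_+$ be the spectral projections of $\sqrt P$ on $[0,1/K)$, $[1/K,K]$ and $(K,\infty)$.

**Step 1.** We show that, for $\operatorname{Im}k>0$, $1/(2K)\le|k|\le2K$ and $f\in L^2\cap L^{8/7}$,
$$\|\mathcal R(k)f\|_8\le C_K\|f\|_{8/7}.\tag{3.2}$$
Since $|H_0(z)|\lesssim|z|^{-1/2}$, the Hardy–Littlewood–Sobolev inequality gives this bound for $U_0=\mathcal R_0(k)f$. As $L^{8/7}\subset H^{-1}$, the functions $U_0$ and $U_1=(P+1)^{-1}f$ are also bounded locally in $H^1$ by $C_K\|f\|_{8/7}$. We have
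$$\mathcal R(k)f=\chi U_1+(1-\chi)U_0-U',\qquad U'=\mathcal R(k)f',$$
where $f'=[\Delta,\chi](U_0-U_1)-(1+k^2)\chi U_1$ is compactly supported and bounded in $L^2$. Lemma 2 bounds $U'$ locally in $H^1$. Finally, $(1-\chi)U'=\mathcal R_0(k)((1-\chi)f'+[\Delta,\chi]U')$ is bounded in $L^8$. This proves (3.2).

**Step 2.** Let $a\in L^{8/3}\cap L^\infty$ be real. By (3.2), Hölder's inequality and Stone's formula,
$$\|a\,\mathbf 1_I(\sqrt P)\,a\|_{L^2\to L^2}\le C_K|I|\,\|a\|_{8/3}^2$$
for every interval $I\subset[1/K,K]$. By Kato's smoothing theorem [RS, Theorem XIII.25], this implies
$$\|a\,e^{it\sqrt P}\Pi g\|_{L^2(\mathbb R\times\mathcal E)}\le C_K\|a\|_{8/3}\|g\|.$$
Taking the supremum over $a$ gives a bound in $L^8_xL^2_t$. The time frequencies lie in $[-K,K]$, so Bernstein's inequality in $t$ yields
$$\|e^{it\sqrt P}\Pi g\|_{L^8(\mathbb R\times\mathcal E)}\le C_K\|g\|.$$

**Step 3.** Let $M$ be the bracket in the statement. Duhamel's formula and Step 2 give $\int\|\Pi\psi\|_8\,dt\le C_KT^{7/8}M$. The Gagliardo–Nirenberg inequalities
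$$\|g\|_8\lesssim\|g\|_{H^1}^{1/4}\|\nabla g\|^{3/4},\qquad\|g\|_8\lesssim\|g\|^{1/4}\|g\|_{H^1}^{3/4}$$
give $\|\Pi_\pm\psi\|_8\lesssim K^{-1/4}\|\psi\|_{H^1}$. We can thus take $\gamma(T)=\inf_K(C_KT^{-1/8}+CK^{-1/4})$. ∎

### 3.3. Quantitative unique continuation

**Lemma 3.** *There is $C_0$, depending only on the configuration, with the following property. If $k\ge1$, $\Delta U+k^2U=0$ in $\mathcal E_{5R_0}$ and $\partial_NU=\Lambda U$, then*
$$\|U\|_{L^2(\mathcal E_{2R_0})}\le e^{C_0k}\|U\|_{L^2(2R_0<r<4R_0)}.$$

*Proof.* **Step 1. A Carleman identity near one body.** The exterior Riemann map provides conformal coordinates $(n,s)\in[0,\ell]\times\mathbb T$ on a collar of the body. We take $\ell\le1/10$ so small that the collars are disjoint and contained in $B_{2R_0}$. In these coordinates,
$$\partial_n^2U+\partial_s^2U+k^2\mu U=0,\qquad\partial_nU=\tilde\Lambda U\ \text{ at }n=0.$$
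Here $\mu$ is smooth and positive, and $\tilde\Lambda=\mu^{1/2}\Lambda$ is symmetric and nonnegative on $L^2(ds)$. In Steps 1 and 2, $|\cdot|$ is the norm of $L^2(\mathbb T)$ and $\|\cdot\|$ is the $L^2$ norm on the collar.

Let $\lambda=Mk$ with $M$ large, and $a=1+n$. Let $\Theta(n)$ equal $1$ on $[0,\ell/2]$ and vanish near $\ell$. The function $w=e^{\lambda(n+n^2/2)}\Theta U$ satisfies
$$(\partial_n-\lambda a)^2w+\partial_s^2w+k^2\mu w=f,\qquad(\partial_n-\lambda)w=\tilde\Lambda w\ \text{ at }n=0,$$
with $f=e^{\lambda(n+n^2/2)}[\partial_n^2,\Theta]U$. Define
$$e(n)=|\partial_nw|^2-|\partial_sw|^2+((\lambda^2a^2-\lambda+k^2\mu)w,w).$$
For large $M$,
$$e'=4\lambda a|\partial_nw|^2+2\operatorname{Re}(f,\partial_nw)+((2\lambda^2a+k^2\partial_n\mu)w,w)\ge\lambda^2|w|^2-\lambda^{-1}|f|^2.$$
Put $g=w|_{n=0}$. Since $\tilde\Lambda\ge0$, we have $e(0)\ge(2\lambda^2-\lambda)|g|^2-|\partial_sg|^2$. As $e(\ell)=0$,
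$$\lambda^2\|w\|^2+(2\lambda^2-\lambda)|g|^2\le\lambda^{-1}\|f\|^2+|\partial_sg|^2.\tag{3.3}$$

**Step 2. High tangential frequencies.** Let $\sigma$ be smooth and even, with $0\le\sigma\le1$, $\sigma=0$ on $[0,5/4]$ and $\sigma=1$ on $[4/3,\infty)$. Put
$$S=|D_s|^{1/2}\sigma(D_s/\lambda),\qquad\tilde w=Sw.$$
Then $\tilde w$ solves the same equation as $w$, with right-hand side $Sf-k^2[S,\mu]w$. Its boundary condition has the additional term $[S,\tilde\Lambda]g$.

The symbol of $S$ has Lipschitz constant $O(\lambda^{-1/2})$, so $[S,\mu]=O(\lambda^{-1/2})$ on $L^2$. It is also bounded in the class $S^{1/2}_{1,0}$ uniformly in $\lambda$, so $[S,\tilde\Lambda]:L^2\to H^{-1/2}$ is uniformly bounded. Moreover $\|\partial_s\tilde w\|\ge\frac54\lambda\|\tilde w\|$. Multiplying the equation by $-\overline{\tilde w}$ and integrating, we obtain
$$\|\nabla\tilde w\|^2-\iint(\lambda^2a^2+k^2\mu)|\tilde w|^2+(\tilde\Lambda Sg,Sg)\lesssim\big(\lambda^{-1/2}\|f\|+\lambda^{1/2}\|w\|+|g|\big)\|\nabla\tilde w\|.$$
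For large $M$ we have $\lambda^2a^2+k^2\mu\le\frac32\lambda^2$, so the left-hand side is at least $\frac1{25}\|\nabla\tilde w\|^2$. By the trace theorem,
$$|\partial_sg|^2\le\tfrac{16}9\lambda^2|g|^2+|Sg|^2_{H^{1/2}}\le\tfrac{16}9\lambda^2|g|^2+C\big(\lambda^{-1}\|f\|^2+\lambda\|w\|^2+|g|^2\big).$$
Inserting this in (3.3) and fixing $M$ large gives $\lambda^3\|w\|^2\lesssim\|f\|^2$. Therefore
$$\|U\|_{L^2(n<\ell/2)}\le e^{Ck}\|U\|_{H^1(\ell/2<n<\ell)}.\tag{3.4}$$

**Step 3. The interior.** Let $\mathcal K$ be the part of $\overline{\mathcal E_{2R_0}}$ outside the collars $\{n<\ell/2\}$, and let $\mathcal O=\{2R_0<r<4R_0\}$. The function $e^{kx_3}U(x)$ is harmonic in $\mathcal E_{4R_0}\times(-1,1)$. The three-ball inequality along chains of balls gives $\vartheta\in(0,1)$ such that
$$\|U\|_{H^1(\mathcal K)}\le e^{Ck}\|U\|_{L^2(\mathcal O)}^{\vartheta}\big(\|U\|_{L^2(\mathcal E_{2R_0})}+\|U\|_{L^2(\mathcal O)}\big)^{1-\vartheta}.$$
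By (3.4), a bound of the same form holds for $\|U\|_{L^2(\mathcal E_{2R_0})}$. The lemma follows. ∎

### 3.4. The resolvent far from the bodies

**Proposition 2.** *There is $R_*$, depending only on the configuration, such that*
$$|(\mathcal R(k)f,f)|\le C_R\|f\|^2$$
*for all $k\ge1$, $R>R_*$ and $f$ supported in $\{R_*\le r\le R\}$.*

*Proof.* We use three facts on Hankel functions, for $x\ge1$ and $n\in\mathbb N$.

(a) $|H_n(x)|$ is decreasing in $x$.

(b) $|H_n(x)|\lesssim1$ if $n\le x$, and $|H_n(x)|\lesssim(1+2n/x)^n$ in general.

(c) $|H_n(x')|\le2(x/x')^{n/2}|H_n(x)|$ if $x\le x'\le n/2$.

Fact (a) is a consequence of Nicholson's formula [Wa, §13.73]. Fact (b) follows from (a), the boundedness of $H_n(n)$, and the recurrence relation. For (c), Bessel's equation shows that the decreasing function $y(t)=|H_n(e^t)|$ satisfies $y''\ge(n^2-e^{2t})y\ge(n/2)^2y$. One then compares $y$ with a hyperbolic cosine.

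Let $R_*\ge6R_0$ and $\|f\|=1$. Put $U=\mathcal R(k)f$ and $U_0=\mathcal R_0(k)f$. Then $\|U_0\|_{L^2(B_R)}\le C_R$, and
$$U-U_0=\sum_nb_nH_{|n|}(kr)e^{in\theta}\qquad(r>R_0).$$
By Green's formula, the fluxes of $U$ and $U_0$ at infinity are $\operatorname{Im}(U,f)$ and $\operatorname{Im}(U_0,f)$. Hence
$$\sum|b_n|^2\le C_R\,\mathfrak b^2,\qquad\mathfrak b^2:=1+|(U,f)|.$$
Put $\mathfrak u=\|U\|_{L^2(\mathcal E_{2R_0})}$. By (a), the $L^2(d\theta)$ norm of $U-U_0$ at $r=\frac32R_0$ is at most $C\mathfrak u+C_R$.

Let $L\ge8R_0$. On $\{2R_0<r<4R_0\}$, we use (c) for $|n|>Lk$ and (b) for $|n|\le Lk$. Lemma 3 then gives
$$\mathfrak u\le e^{C_0k}\big(C(3/4)^{Lk/2}\mathfrak u+C_Re^{C_Lk}\mathfrak b\big).$$
Fixing $L$ large, we get $\mathfrak u\le C_Re^{C_1k}\mathfrak b$, where $C_1$ depends only on the configuration.

Now let $r\ge R_*$. By (b), the modes $|n|\le kR_*$ contribute at most $C_R\mathfrak b$ to $U-U_0$. For the other modes, (a) and (c) give
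$$|H_{|n|}(kr)|\le2(3R_0/R_*)^{kR_*/2}\,|H_{|n|}(\tfrac32kR_0)|.$$
Choose $R_*$ such that $(3R_0/R_*)^{R_*/2}\le e^{-C_1}$. Then $\|U\|_{L^2(R_*<r<R)}\le C_R\mathfrak b$. Thus $\mathfrak b^2\le1+C_R\mathfrak b$, and $\mathfrak b$ is bounded. ∎

### 3.5. Time integrability of the local energy

**Proposition 3.** *If $\zeta_0$ and $\phi_0$ vanish for $r<R_*$, then* (D) *holds.*

*Proof.* By local elliptic regularity, it suffices to treat the time derivatives $\partial_t^j\phi_L$. By Stone's formula, the part of $\phi_L$ with frequencies at most $1$ is
$$\frac1{\pi i}\int_0^1(\mathcal R(k)-\mathcal R(-k))\big(k\cos(tk)\phi_0-\sin(tk)\zeta_0\big)\,dk.$$
Lemma 2 and Plancherel's theorem show that all its time derivatives are in $L^2(\mathbb R\times\mathcal E_R)$.

For high frequencies we use Rosenblum's argument [RS, §XI.3]. Suppose that $f$ has a bounded spectral density $\mu_f$. The density of the mixed spectral measure of $f$ and $g$ is bounded by $(\mu_f\mu_g)^{1/2}$, where $\mu_g$ is the density of the absolutely continuous part for $g$. Plancherel's theorem gives
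$$\int_{\mathbb R}|(e^{it\sqrt P}f,g)|^2dt\le2\pi\|\mu_f\|_{L^\infty}\|g\|^2.$$
The operator $\mathbf 1_{B_R}(1+P)^{-1}$ is Hilbert–Schmidt, because $(1+P)^{-1}$ maps $L^2$ to $H^2\subset L^\infty$. Summing over an orthonormal basis, we obtain
$$\int_{\mathbb R}\|e^{it\sqrt P}f\|^2_{L^2(\mathcal E_R)}dt\le C_R\sup_k\,(1+k^2)^2\mu_f(k).\tag{3.5}$$

The functions $P^j\phi_0$ and $P^j\zeta_0$ are supported in $\{R_*\le r\le R_1\}$. By (3.1) and Proposition 2, $\mu_{\phi_0}$ and $\mu_{\zeta_0}$ therefore decay faster than any power of $k$. Hence (3.5) applies to the high frequency part of every $\partial_t^j\phi_L$. ∎

## 4. An approximate solution

We assume (D) throughout this section, except in Remark 2. Since (D) gives no decay rate, we measure the far field in norms that are integrated in time.

### 4.1. Function spaces and the far field

Consider functions of $(t,r,\theta)$, possibly depending on $\varepsilon$, with $t\in\mathbb R$ and $R_2\le r\lesssim\varepsilon^{-2}$. We say that $f\in\mathcal X^a$ if, for each $\alpha$, the function $r^aZ^\alpha f(\cdot,r,\cdot)$ is bounded in $L^2(\mathbb R\times\mathbb T)$, uniformly in $r$ and $\varepsilon$. The class $\mathcal Y^a$ is defined in the same way with $L^1$ in place of $L^2$.

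By Sobolev embedding, elements of $\mathcal X^a$ are $O(r^{-a})$ with all their $Z$-derivatives. Using also $\varepsilon\lesssim r^{-1/2}$, we have
$$\mathcal Y^a\subset\mathcal X^a,\qquad\mathcal X^a\mathcal X^b\subset\mathcal Y^{a+b},\qquad\varepsilon\mathcal X^a\subset\mathcal X^{a+1/2},\qquad\varepsilon\mathcal Y^a\subset\mathcal Y^{a+1/2}.\tag{4.1}$$
The embedding $W^{1,1}\subset L^2$ in the variables $(r,\theta)$, applied on dyadic annuli $r\sim2^l$, gives
$$\int_{\mathbb R}\|Z^\alpha f\|_{L^2(dx)}dt\lesssim\sum_l2^{l/2}\,2^{l(1-7/4)}\lesssim1\qquad\text{for }f\in\mathcal Y^{7/4}.\tag{4.2}$$

**Lemma 4.** *We have $V_0\in H^\infty(\mathbb R\times\mathbb T)$ and $u_L-r^{-1/2}V_0(1,\omega)\in\mathcal X^{5/4}$. In particular, $\tau_*>0$.*

*Proof.* Let $\hat G=\int e^{ikt}G\,dt$. By (D), $(1+|k|)^n\hat G\in L^2$ for every $n$. Since $\hat G=[\Delta,\chi]\mathcal R(k)(-\zeta_0-ik\phi_0)$, Lemma 2 shows that $\hat G=O(|\log|k||)$ near $k=0$. Thus
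$$\int|k|^{-1/2}(1+|k|)^n\|\hat G(k)\|^2dk<\infty\quad\text{for every }n.\tag{4.3}$$
It suffices to consider $k>0$. For $r\ge R_2$ and $\rho=|x-y|$,
$$\hat u_L=-\frac k4\int\Big(H_0(k\rho),\ iH_1(k\rho)\frac{x-y}\rho\Big)\hat G(k,y)\,dy.$$
Both $H_0(z)$ and $iH_1(z)$ have the form $c\,e^{iz}(z^{-1/2}+e(z))$, with the same constant $c$ and with $|z^le^{(l)}(z)|\lesssim z^{-5/4}$ for all $z>0$. Also $\rho=r-\omega\cdot y+O(1/r)$. Hence
$$\hat u_L=-\frac c4k^{1/2}r^{-1/2}e^{ikr}(1,\omega)\int e^{-ik\omega\cdot y}\hat G\,dy+O\big((1+k)^nk^{-1/4}r^{-5/4}\|\hat G(k)\|\big)$$
for some $n$. The $Z$-derivatives of the remainder satisfy the same bound with a larger $n$. We conclude by (4.3) and Plancherel's theorem, the leading term being identified by (2.3). ∎

### 4.2. Construction and estimate of the residual

Fix $0<\tau_1<\tau_2<\tau_*$ and put $T_1=\tau_1^2/\varepsilon^2$. The method of characteristics gives a solution $V\in C^\infty([0,\tau_2];H^\infty)$ of (1.2), which vanishes for $q\ge R_1$. The function $\Phi=F-\frac32\int_0^\tau V^2d\tau'$ satisfies
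$$\partial_\tau\Phi+\tfrac32(\partial_q\Phi)^2=0,\qquad\partial_q\Phi=V.\tag{4.4}$$
From now on, $V$ and $\Phi$ are evaluated at $(\tau,q,\theta)=(\varepsilon\sqrt r,r-t,\theta)$. For $t\le T_1$ and small $\varepsilon$, only values $\tau\le\tau_2$ occur in $\{q\le R_1\}$.

Let $\beta(r)$ be smooth, equal to $0$ for $r\le R_2$ and to $1$ for $r\ge R_2+1$. Define
$$\phi_c=r^{-1/2}(\Phi-F),\qquad\phi_a=\varepsilon(\phi_L+\beta\phi_c),\qquad\zeta_a=-\partial_t\phi_a-\tfrac12|\nabla\phi_a|^2,$$
and $u_a=(\zeta_a,\nabla\phi_a)$. To restore the boundary condition, put
$$g_a=\chi\zeta_a\nabla\phi_a,\qquad W_a=W(u_a)-(0,g_a),\qquad f_a=\partial_t\zeta_a+\nabla\cdot W_a^{\rm II}.$$
Then $\partial_t\phi_a+W_a^{\rm I}=0$ in $\mathcal E$ and $N\cdot W_a^{\rm II}=\Lambda\phi_a$ on $\Gamma$. Finally, let
$$A(t)=\sum_{|\alpha|\le m+1}\|\partial_{t,x}^\alpha u_a\|_\infty,\qquad\varrho(t)=|\!|\!|f_a|\!|\!|_m+|\!|\!|g_a|\!|\!|_{m+1}.$$

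**Proposition 4.** *On $[0,T_1]$ we have*
$$A\lesssim\varepsilon,\qquad\varrho\lesssim\varepsilon^2,\qquad\int_0^{T_1}A\,dt\lesssim1,\qquad\int_0^{T_1}\varrho\,dt\lesssim\varepsilon^2.\tag{4.5}$$

*Proof.* **Step 1. The residual.** The function $V$ and its $\tau$-derivatives belong to $\mathcal X^0$. Hence
$$\phi_c=-\tfrac32\varepsilon\int_0^1V^2(\sigma\varepsilon\sqrt r,r-t,\theta)\,d\sigma\in\varepsilon\mathcal Y^0.$$
Since $\Box\phi_L=0$,
$$f_a+\nabla\cdot g_a=-\varepsilon\Box(\beta\phi_c)-\tfrac12\partial_t|\nabla\phi_a|^2-\nabla\cdot(\partial_t\phi_a\nabla\phi_a)-\tfrac12\nabla\cdot(|\nabla\phi_a|^2\nabla\phi_a).\tag{4.6}$$
For $r\le R_2+1$, (D) shows that $g_a$ and all the terms on the right, with their derivatives, are $O(\varepsilon^2)$ in $L^1_tL^2_x\cap L^\infty_tL^2_x$.

Let $r\ge R_2+1$, so that $g_a=0$. We have $(-\partial_t\phi_c,\nabla\phi_c)-r^{-1/2}(V-V_0)(1,\omega)\in\varepsilon\mathcal Y^1$. By Lemma 4 and (4.1),
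$$(-\partial_t\phi_a,\nabla\phi_a)\ \text{ and }\ u_a\quad\text{belong to}\quad\varepsilon r^{-1/2}V(1,\omega)+\varepsilon\mathcal X^{5/4}.\tag{4.7}$$
The two quadratic terms in (4.6) therefore add up to $\frac32\varepsilon^2r^{-1}\partial_q(V^2)$ modulo $\varepsilon^2\mathcal Y^{7/4}$. The cubic term belongs to $\varepsilon^3\mathcal Y^{3/2}\subset\varepsilon^2\mathcal Y^2$.

With $\tau_r=\varepsilon/(2\sqrt r)$ and $\tau_{rr}=\partial_r\tau_r$, we compute
$$\Box\phi_c=-r^{-1/2}\Big(2\tau_r\partial_\tau V+\tau_r^2\partial_\tau^2\Phi+\tau_{rr}\partial_\tau\Phi+r^{-2}(\partial_\theta^2+\tfrac14)(\Phi-F)\Big).$$
By (4.4), this equals $\frac32\varepsilon r^{-1}\partial_q(V^2)$ modulo $\varepsilon\mathcal Y^2$. The leading terms in (4.6) cancel, and so
$$f_a\in\varepsilon^2\mathcal Y^{7/4}.\tag{4.8}$$
The bounds on $\varrho$ follow from (4.2) and from the pointwise bound $O(r^{-7/4})$.

**Step 2. The uniform norm.** The bound $A\lesssim\varepsilon$ is clear from (4.7). If $f\in\mathcal X^{5/4}$, Sobolev embedding in $(r,\theta)$ gives $\int\sup_x|Z^\alpha f|^2dt\lesssim\int r^{-5/2}dr<\infty$. The remainder in (4.7) thus contributes $O(\varepsilon T_1^{1/2})=O(1)$ to $\int A$. By (D), so does the region $r\le R_2+1$.

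For the main term, let
$$\mathfrak n(q)=\sum_{|\alpha|\le m+3}\int_0^{\tau_2}\!\!\int_{\mathbb T}|\partial_{\tau,q,\theta}^\alpha V|^2\,d\theta\,d\tau\in L^1(\mathbb R).$$
For $|\alpha|\le m+1$, Sobolev embedding gives
$$|Z^\alpha(r^{-1/2}V)|^2\lesssim\frac1r\int_{-t}^{-t+2r}\mathfrak n(q)\,dq\lesssim(\mathcal M\mathfrak n)(-t),$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. By the weak type $(1,1)$ inequality, the set where $(\mathcal M\mathfrak n)^{1/2}>s$ has measure $O(s^{-2})$. The integral of $(\mathcal M\mathfrak n)^{1/2}$ over an interval of length $T_1$ is therefore $O(T_1^{1/2})$. This completes the proof. ∎

**Remark 2.** In a region where $q$ is bounded, (D) is not needed. Suppose that $\Phi$ is a smooth solution of (4.4) there, and that $\Phi-F$ and its $(q,\theta)$-derivatives are $O(\tau)$. Let both $\mathcal X^a$ and $\mathcal Y^a$ now mean "$O(r^{-a})$ with all $Z$-derivatives". Then (4.1) still holds, and (2.3) replaces Lemma 4. The computation of Step 1 gives (4.7) and (4.8) in this pointwise sense.

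## 5. Existence up to the breaking time

We first prove an energy estimate for the error. We then use Proposition 1 to show that the error is too dispersed to affect this estimate.

### 5.1. Energy estimates for the error

Let $u\in\mathbb W^m_T$ be the solution, and put $\psi=\phi-\phi_a$ and $w=u-u_a=(\eta,\nabla\psi)$. Then $W(u)-W_a=w+z$, with
$$z=2Q(u_a,w)+Q(w,w)+(0,g_a).$$
The error solves
$$
\begin{cases}
\partial_t\psi+\eta+z^{\rm I}=0,\qquad\partial_t\eta+\nabla\cdot(\nabla\psi+z^{\rm II})=-f_a&\text{in }\mathcal E,\\
N\cdot(\nabla\psi+z^{\rm II})=\Lambda\psi&\text{on }\Gamma.
\end{cases}\tag{5.1}
$$
Write $w_j=\partial_t^jw$ and $\psi_j=\partial_t^j\psi$, and set
$$E=|\!|\!|w|\!|\!|_m,\qquad E_0=\sum_{j\le m}\|w_j\|,\qquad D=\sum_{j=1}^{m-2}\|w_j\|_\infty.$$
The usual product estimates give
$$|\!|\!|z|\!|\!|_m\lesssim(A+E)E+\varrho.\tag{5.2}$$
We have $\phi_a=\varepsilon\phi_L$ for small $t$. Assumption 1 and the interior equations therefore give $E(0)\lesssim\varepsilon^2$.

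**Proposition 5.** *Suppose that the bounds* (4.5) *hold on $[0,T]$, that $E\le\varepsilon$ there, and that $\varepsilon$ is small. Then*
$$E(t)\le C\varepsilon^2\exp\Big(C\int_0^tD\,dt'\Big).$$

*Proof.* **Step 1. Time derivatives.** For $0\le j\le m$, write
$$W_j:=\partial_t^j(w+z)=\Sigma(u)w_j+C_j.$$
For $j=0$, we have $C_0=-Q(w,w)+(0,g_a)$. For $j\ge1$, the term $C_j-(0,\partial_t^jg_a)$ is a linear combination of the $Q(\partial_t^{j-i}u_a,w_i)$ with $i<j$ and of the $Q(w_i,w_{j-i})$ with $0<i<j$. Every product of two errors in $\partial_tC_j$ contains a factor $w_i$ with $1\le i\le(m+1)/2\le m-2$. Hence
$$\|C_j\|\lesssim\varepsilon E_0+\varrho,\qquad\|\partial_tC_j\|\lesssim(A+D)E_0+\varrho.$$

Apply $\partial_t^j$ to (5.1), multiply the second equation by $W_j^{\rm I}=-\partial_t\psi_j$, and integrate by parts. This gives
$$(\partial_tw_j,W_j)+\tfrac12\tfrac d{dt}\langle\Lambda\psi_j,\psi_j\rangle=-(\partial_t^jf_a,W_j^{\rm I}).$$
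The quantity $e_j=\frac12(w_j,\Sigma w_j)+(w_j,C_j)+\frac12\langle\Lambda\psi_j,\psi_j\rangle$ therefore satisfies
$$e_j'=\tfrac12(w_j,(\partial_t\Sigma)w_j)+(w_j,\partial_tC_j)-(\partial_t^jf_a,W_j^{\rm I}).\tag{5.3}$$
For $j=m$, this identity is justified by mollifying in time and using Friedrichs' commutator lemma, since $\Sigma(u)$ is Lipschitz in $t$.

For a large constant $C$, the quantity $e=\sum e_j+C\varepsilon^4$ is comparable to $E_0^2+\varepsilon^4$. By (5.3), $e'\lesssim(A+D)e+\varrho e^{1/2}$. Gronwall's lemma and (4.5) give the stated bound for $E_0$.

**Step 2. Space derivatives.** By (5.1),
$$\nabla\eta=-\partial_t\nabla\psi-\nabla z^{\rm I},\qquad\Delta\psi=-\partial_t\eta-\nabla\cdot z^{\rm II}-f_a,\qquad\partial_N\psi-\Lambda\psi=-N\cdot z^{\rm II}.$$
For $j+s+1\le m$, estimate (2.1) thus yields
$$\|w_j\|_{H^{s+1}}\lesssim\|w_{j+1}\|_{H^s}+\|w_j\|+|\!|\!|z|\!|\!|_m+\varrho.$$
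By induction on $s$ and (5.2), we get $E\lesssim E_0+\varepsilon E+\varepsilon^2$. The proposition follows. ∎

**Corollary 1.** *Let the data satisfy only Assumption 1, and fix $t_0>0$. For small $\varepsilon$, we have $T_\varepsilon>t_0$ and $u=\varepsilon u_L+O(\varepsilon^2)$ in $\mathbb W^m_{t_0}$. Every $C^1$ solution coincides with this one on $[0,t_0]$.*

*Proof.* Take $\phi_a=\varepsilon\phi_L$. The bounds (4.5) are immediate on $[0,t_0]$, and $D\lesssim E$. Proposition 5 and a continuity argument give the first assertion.

For uniqueness, replace $u_a$ by the solution just obtained, with $f_a=g_a=0$, and use (5.3) with $j=0$. It shows that a $C^1$ solution coincides with this solution as long as it remains small in $L^\infty$. By continuity, they coincide on $[0,t_0]$. ∎

### 5.2. The lower bound

**Theorem 2.** *Suppose that Assumption 1 and* (D) *hold, and let $0<\tau_1<\tau_*$. For small $\varepsilon$, we have $T_\varepsilon>T_1=\tau_1^2/\varepsilon^2$ and $\sup_{[0,T_1]}|\!|\!|u-u_a|\!|\!|_m\lesssim\varepsilon^2$.*

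*Proof.* Let $T\le T_1$, with $T<T_\varepsilon$, be such that
$$\sup_{[0,T]}E\le\varepsilon,\qquad\int_0^TD\,dt\le1.\tag{5.4}$$
Propositions 4 and 5 give $E\lesssim\varepsilon^2$. Since $T\varepsilon^2\lesssim1$, (5.2) gives
$$\sup_{[0,T]}|\!|\!|z|\!|\!|_m+\int_0^T|\!|\!|z|\!|\!|_m\,dt\lesssim\varepsilon^2.$$

Eliminating $\eta$ from (5.1), we find $\partial_t^2\psi+P\psi=f$, where
$$\langle f,\xi\rangle=(f_a-\partial_tz^{\rm I},\xi)-(z^{\rm II},\nabla\xi)\qquad(\xi\in H^1(\mathcal E)).$$
Let $1\le j\le m-1$. Then $\|\partial_t^jf\|_{L^1(0,T;H^{-1})}\lesssim\varepsilon^2$. Since $\psi_j=-\partial_t^{j-1}(\eta+z^{\rm I})$, we also have
$$\|\psi_j\|_{H^{m+1-j}}+\|\partial_t\psi_j\|\lesssim\varepsilon^2.$$
Proposition 1 therefore gives
$$\int_0^T\|\psi_j\|_8\,dt\lesssim T_1\gamma(T_1)\varepsilon^2\lesssim\gamma(T_1).$$

For $1\le j\le m-2$, we have $w_j=(-\psi_{j+1}-\partial_t^jz^{\rm I},\nabla\psi_j)$. We apply the interpolation inequalities
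$$\|g\|_\infty\lesssim\|g\|_8^{1/3}\|g\|_{H^2}^{2/3},\qquad\|\nabla g\|_\infty\lesssim\|g\|_8^{1/3}\|g\|_{H^3}^{2/3}$$
to $\psi_{j+1}$ and $\psi_j$ respectively. Hölder's inequality in time gives
$$\int_0^TD\,dt\lesssim\gamma(T_1)^{1/3}(T_1\varepsilon^2)^{2/3}+\varepsilon^2.$$
The right-hand side tends to $0$ with $\varepsilon$. Both inequalities in (5.4) are thus strictly improved, so they persist as long as the solution exists in $[0,T_1]$. The solution then stays bounded in $H^m$ and small in $L^\infty$. By Section 2.2, it extends beyond $T_1$. ∎

## 6. Wave breaking

We no longer assume (D). In Section 6.1 we compute the solution ahead of a suitable front, possibly beyond the slow time $\tau_*$. In Section 6.2 we prove a Hopf–Lax inequality, using only the bound (2.2) behind that front. In Section 6.3 we show that these two results are incompatible after $\tau_*$.

### 6.1. The solution ahead of a front

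Let $\tau_1>0$ and $Y\in\mathbb R$ be such that
$$1+3\tau_1\partial_qV_0(y,\theta)>0\qquad\text{for all }y\ge Y,\ \theta\in\mathbb T.\tag{6.1}$$
By compactness, (6.1) remains true if $Y$ is slightly decreased and $\tau_1$ slightly increased. The corresponding characteristics define a smooth solution of (4.4) by
$$q=y+3\tau V_0(y,\theta),\qquad V=V_0(y,\theta),\qquad\Phi=F(y,\theta)+\frac{(q-y)^2}{6\tau}.\tag{6.2}$$
Fix $\nu>0$, put $T_1=\tau_1^2/\varepsilon^2$, and define
$$\mathfrak q(\tau,\theta)=Y+\nu\tau+3\tau V_0(Y+\nu\tau,\theta),\qquad\Omega(t)=\{r-t\ge\mathfrak q(\varepsilon\sqrt t,\theta)\}.$$
For large $t\le T_1$, we define $u_a$ in $\Omega(t)$ from this $\Phi$ as in Section 4.2. Remark 2 applies to it.

**Proposition 6.** *There is $t_0$ such that, for small $\varepsilon$, every $C^1$ solution on $[0,T_1]$ satisfies*
$$|\partial_{r,\theta}^\alpha(u-u_a)|\lesssim\varepsilon^2t^{-1/2}\qquad\text{in }\Omega(t),\quad t_0\le t\le T_1,\quad|\alpha|\le2.$$

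*Proof.* Let $\mathfrak d=(\partial_1,\partial_2,\partial_\theta)$, where $\partial_\theta$ acts on vector fields as a Lie derivative. These operators commute with $\mathcal D$ and satisfy the Leibniz rule for $Q$. Put $w=u-u_a$ and
$$H(t)=\sum_{|\alpha|\le4}\|\mathfrak d^\alpha w\|_{L^2(\Omega(t))}.$$
Sobolev embedding in the variables $(q-\mathfrak q,\theta)$ gives
$$|\mathfrak d^\alpha w|\lesssim t^{-1/2}H\qquad\text{for }|\alpha|\le2.\tag{6.3}$$
By Corollary 1, $H(t_0)\le C(t_0)\varepsilon^2$. We argue by continuity, assuming $H\le\varepsilon^{3/2}$.

We first check that the lateral boundary is spacelike. On it, we have $\partial_\theta\mathfrak q=O(\tau)$ and $\partial_\tau\mathfrak q\ge3V+c\nu$ with $c>0$, by (6.1). Its speed along the unit normal $n$ pointing into $\Omega(t)$ is thus at least
$$1+\tfrac12\varepsilon t^{-1/2}(3V+c\nu)-O(\varepsilon^2/t).$$
By (4.7) and (6.3), the largest characteristic speed is
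$$n\cdot v+\sqrt h=1+\tfrac32\varepsilon t^{-1/2}V+O(\varepsilon t^{-5/4}+\varepsilon^{3/2}t^{-1/2}).$$
The first speed is the larger one for $t\geq t_0$, if $t_0$ is large and $\varepsilon$ is small. Consequently, the $C^1$ solution keeps in $\Omega(t)$ the $H^5$ regularity that it has at time $t_0$. This follows from local existence, uniqueness in domains of determinacy, and the $C^1$ continuation criterion [Ma, Ch. 2].

In $\Omega(t)$, the error solves $\partial_tw+\mathcal D(w+2Q(u_a,w)+Q(w,w))=-(f_a,0)$. The part of $\Omega(t)$ where $q\le R_1$ has area $O(t)$. By (4.7), (4.8) and (6.3), we get for $|\alpha|\le4$
$$\big\|\partial_t\mathfrak d^\alpha w+\mathcal D(\Sigma(u)\mathfrak d^\alpha w)\big\|_{L^2(\Omega(t))}\lesssim\varepsilon t^{-1/2}H+\varepsilon^2t^{-5/4}.$$
Moreover $|\partial_tu|\lesssim|\nabla u|\lesssim\varepsilon t^{-1/2}$. We take the scalar product with $\Sigma(u)\mathfrak d^\alpha w$. The boundary flux has the favorable sign, because the boundary is spacelike. Since $\int_{t_0}^{T_1}\varepsilon t^{-1/2}dt\le2\tau_1$, Gronwall's lemma gives $H\lesssim\varepsilon^2$. This closes the continuity argument, and (6.3) gives the result. ∎

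### 6.2. A Hopf–Lax inequality

**Proposition 7.** *In the setting of Section 6.1, suppose that $C^1$ solutions with $h>0$ exist on $[0,T_1]$ for a sequence $\varepsilon\to0$. If $q_1>\mathfrak q(\tau_1,\theta_0)$, then for every $y\in\mathbb R$,*
$$\Phi(\tau_1,q_1,\theta_0)\le F(y,\theta_0)+\frac{(q_1-y)^2}{6\tau_1}.\tag{6.4}$$

*Proof.* Put
$$a=\frac{q_1-y}{3\tau_1},\qquad\ell(t)=y+3a\varepsilon\sqrt t,\qquad c(t)=a\varepsilon t^{-1/2}.$$
Then $\ell'=\frac32c$ and $\ell(T_1)=q_1$. Let $\vartheta(\theta)$ and $\varpi(s)$ be smooth nonnegative functions of integral $1$, supported near $\theta_0$ and $0$ respectively. Let $\kappa''=\varpi$, with $\kappa=0$ near $-\infty$. We take the supports so small that $q\ge\mathfrak q(\tau_1,\theta)$ on the support of $\vartheta(\theta)\kappa(q-q_1)$. Define
$$\Theta=r^{-1/2}\vartheta(\theta)\kappa(q-\ell),\qquad p=r^{-1/2}\vartheta(\theta)\varpi(q-\ell)\ge0.$$

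Let $t_0\le t\le T_1$, where $t_0$ is any large number. The solution vanishes for $q\ge R_1$, so all the integrals below are over a strip $\{|q|\le L\}$. This strip has area $O(t)$ and does not meet the bodies. By (2.2) and the Cauchy–Schwarz inequality, $\zeta$ and $hv$ are $O(\varepsilon t^{1/2})$ in $L^1$ of the strip. We also have $\varepsilon\lesssim t^{-1/2}$. The implicit constants below do not depend on $t_0$.

**Step 1. A differential inequality.** The momentum satisfies
$$\partial_t(hv)+\nabla\cdot(hv\otimes v)+\nabla(\zeta+\tfrac12\zeta^2)=0.$$
Together with the mass equation, this shows that $I(t)=\int(hv\cdot\nabla\Theta-\zeta\partial_t\Theta)\,dx$ satisfies
$$I'=\int\Big(-\zeta\Box\Theta+h\nabla^2\Theta(v,v)+\tfrac12\zeta^2\Delta\Theta\Big)dx.$$
On the strip, $\Box\Theta=3cp+O(t^{-5/2})$ and $\nabla^2\Theta=p\,\omega\otimes\omega+O(t^{-3/2})$. With $v_r=v\cdot\omega$, we obtain
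$$I'=\int p\big(-3c\zeta+hv_r^2+\tfrac12\zeta^2\big)dx+O(\varepsilon t^{-2}).$$
Since $h(v_r-c)^2+\frac12(\zeta-c)^2\ge0$,
$$-3c\zeta+hv_r^2+\tfrac12\zeta^2\ge2c(hv_r-\zeta)-\tfrac32c^2-c^2\zeta.$$
The last term contributes $O(\varepsilon^3/t)=O(\varepsilon t^{-2})$ to $I'$. The first is almost a time derivative. Indeed, by the mass equation, $\tilde I(t)=c\int\zeta r^{-1/2}\vartheta\kappa'(q-\ell)\,dx$ satisfies
$$\tilde I=O(\varepsilon^2),\qquad\tilde I'=c\int p(hv_r-\zeta)\,dx+O(\varepsilon t^{-2}).$$
Finally, $\int p\,dx=t^{1/2}+O(t^{-1/2})$. Integrating in time gives
$$I(T_1)-I(t_0)\ge-3a^2\tau_1\varepsilon-C(\varepsilon/t_0+\varepsilon^2).\tag{6.5}$$

**Step 2. The endpoints.** We have
$$I(t)=\int r^{-1/2}\vartheta\kappa'(q-\ell)(hv_r+\zeta)\,dx+O(\varepsilon/t).$$
At time $t_0$ we use Corollary 1 and (2.3). At time $T_1$ we use Proposition 6 and (4.7). After an integration by parts in $q$, we find as $\varepsilon\to0$
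$$\varepsilon^{-1}I(t_0)=-2\iint\vartheta\,\varpi(q-y)F\,dq\,d\theta+O(1/t_0)+o(1),$$
$$\varepsilon^{-1}I(T_1)=-2\iint\vartheta\,\varpi(q-q_1)\Phi(\tau_1,q,\theta)\,dq\,d\theta+o(1).$$
Divide (6.5) by $\varepsilon$, let $\varepsilon\to0$, and then let $t_0\to\infty$. Shrinking the supports of $\vartheta$ and $\varpi$ gives
$$\Phi(\tau_1,q_1,\theta_0)\le F(y,\theta_0)+\tfrac32a^2\tau_1,$$
which is (6.4). ∎

### 6.3. Completion of the proof of Theorem 1

*Proof of (i).* Lemma 1 gives $\tau_*<\infty$. By Sard's theorem, there are $\tau_1>\tau_*$, arbitrarily close to $\tau_*$, such that $-1/(3\tau_1)$ is a regular value of $\partial_qV_0$. Fix such a $\tau_1$.

The closed set $\{(y,\theta):1+3\tau_1\partial_qV_0\le0\}$ is nonempty and contained in $\{y\le R_1\}$. Let $(y_c,\theta_0)$ be a point of this set where $y$ is maximal. The function $1+3\tau_1\partial_qV_0(y_c,\cdot)$ is nonnegative and vanishes at $\theta_0$, so its $\theta$-derivative vanishes there. By the choice of $\tau_1$, it follows that $\partial_q^2V_0(y_c,\theta_0)\ne0$.

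Define
$$S(y;q)=F(y,\theta_0)+\frac{(q-y)^2}{6\tau_1},\qquad q(y)=y+3\tau_1V_0(y,\theta_0).$$
At $y=y_c$, the first two derivatives of $S(\cdot;q(y_c))$ vanish and the third does not. Hence there is $y_2$ with $S(y_2;q(y_c))<S(y_c;q(y_c))$. By continuity, there is $y_1>y_c$ such that
$$S(y_2;q_1)<S(y_1;q_1),\qquad q_1:=q(y_1).\tag{6.6}$$

Choose $Y\in(y_c,y_1)$ and $\nu>0$ with $Y+\nu\tau_1<y_1$. Then (6.1) holds and $q_1>\mathfrak q(\tau_1,\theta_0)$. By (6.2), $\Phi(\tau_1,q_1,\theta_0)=S(y_1;q_1)$. Thus (6.6) contradicts (6.4) with $y=y_2$. By Proposition 7, $T^1_\varepsilon\le\tau_1^2/\varepsilon^2$ for all small $\varepsilon$. Letting $\tau_1\to\tau_*$ proves (i).

*Proof of (ii).* Let $R_*$ be the radius of Proposition 2. Proposition 3 gives (D), Lemma 4 gives $\tau_*>0$, and Theorem 2 gives $\liminf\varepsilon^2T_\varepsilon\ge\tau_*^2$. We conclude by (i), since $T_\varepsilon\le T_\varepsilon^1$.

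*Proof of (iii).* For $\tau_1=\tau<\tau_*$, condition (6.1) holds for every $Y$. Proposition 6 and (4.7) give the convergence. Along characteristics, $\partial_qV=\partial_qV_0/(1+3\tau\partial_qV_0)$. Since $V_0\in H^\infty$, the function $\partial_qV_0$ attains its minimum $-1/(3\tau_*)$. Hence $\min\partial_qV=-1/(3(\tau_*-\tau))$. ∎
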